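\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\nm}[1]{\left\Vert#1\right\Vert}
\newcommand{\br}[1]{\left\langle#1\right\rangle}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\en}{\mathcal{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent Step #1.\\}

\begin{document}

\title{Steady Navier-Stokes-Fourier Flow from Hard Spheres with In-Flow Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study deterministic hard spheres in a bounded Lipschitz domain of $\R^3$ whose boundary absorbs outgoing spheres and injects new ones at random. We prove that in the Boltzmann-Grad limit the gas follows the Boltzmann equation with in-flow boundary for as long as that equation has a solution bounded by a Gaussian. The data need not be small, continuous or compatible, and the domain need not be convex. In particular, every such stationary solution is a limit of hard-sphere dynamics for arbitrarily long times, at any Knudsen number. As a consequence, we derive the steady incompressible Navier-Stokes-Fourier system, together with its boundary conditions, from Newton's laws.
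\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem Formulation}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain with outward normal $\vec n$, and let
$\gamma_-=\{(x,v)\in\partial\Omega\times\R^3:\ v\cdot\vec n(x)<0\}$. The Boltzmann equation with Knudsen number $\kappa>0$ and in-flow boundary reads
\begin{equation}\label{boltzmann}
\left\{
\begin{array}{rcll}
\partial_tf+v\cdot\nabla_xf&=&\kappa^{-1}Q[f,f]&\text{in }(0,T]\times\Omega\times\R^3,\\
f&=&f_0&\text{at }t=0,\\
f&=&f_b&\text{on }(0,T]\times\gamma_-.
\end{array}
\right.
\end{equation}
Writing $b=\omega\cdot(u-v)$, the collision operator is
\begin{equation}
Q[f,f](v)=\int_{\R^3}\int_{\mathbb S^2}b_+\Big(f(u-b\omega)f(v+b\omega)-f(u)f(v)\Big)\ud\omega\ud u .
\end{equation}
A solution always means a mild solution: for each $t$ and almost every $(x,v)$, the equation holds after integration along the backward characteristic, up to time $0$ or to its first point on $\partial\Omega$. Our only assumption is that $f_0$, $f_b$ and $f$ are measurable and that, for some $A,\beta>0$,
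\begin{equation}\label{gaussian}
0\le f_0,\ f_b,\ f\le A\ue^{-\beta\abs{v}^2}.
\end{equation}

The microscopic system consists of spheres of diameter $\e$. Set $\mu=\kappa^{-1}\e^{-2}$. The \emph{births} $(s,x,v)$ form a Poisson process of intensity $\mu\lambda$, where
\begin{equation}
\lambda=f_0(x,v)\,\delta_0(\mathrm{d}s)\ud x\ud v+\id_{\gamma_-}f_b(s,x,v)\abs{v\cdot\vec n}\ud s\ud S(x)\ud v .
\end{equation}
Each birth introduces at time $s$ a sphere with center $x$ and velocity $v$. The spheres move freely and collide elastically. A sphere is removed in two situations:
\begin{enumerate}
\item[(R1)] its center reaches $\partial\Omega$ after its birth;
\item[(R2)] another sphere is born at distance less than $\e$ from its center.
\end{enumerate}
Rule (R2) only prevents overlaps. It acts at time $0$, where it removes both spheres of an overlapping pair, and afterwards only within distance $\e$ of $\partial\Omega$. All the randomness is in the births.

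Let $z_i(t)=(x_i(t),v_i(t))$ be the spheres present at time $t$. The empirical measure and the correlation functions $f_n^{\e}$ are defined by
\begin{equation}
\pi^{\e}_t=\frac1\mu\sum_i\delta_{z_i(t)},\qquad
\int\phi\,f_n^{\e}(t)\ud Z_n=\frac1{\mu^n}\,\EE\sum_{i_1,\dots,i_n\text{ distinct}}\phi\big(z_{i_1}(t),\dots,z_{i_n}(t)\big).
\end{equation}
Our aim is to identify their limits as $\e\to0$, and then as $\kappa\to0$.

\subsection{History}

Hilbert's sixth problem asks for a passage from Newton's laws to fluid equations, with the Boltzmann equation as the intermediate step. A steady flow has to be driven, typically by its boundary, and both halves of the program then become harder.

The second half is now well developed. The stationary hydrodynamic limit was proved for diffusive boundary in \cite{EGKM}. For in-flow boundary, where the Knudsen layer appears at leading order, it was studied by Wu \cite{Wu} in a disk and proved by Ouyang and Wu \cite{OW} in general smooth domains. These works start from the Boltzmann equation.

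For the first half, Lanford's theorem \cite{Lanford} covers a fraction of a mean free time. Its versions with a boundary, namely a specular half-space \cite{Dolmaire} and isotropic reflection \cite{LeBihan}, have the same restriction. Steady states were treated for self-diffusion \cite{LS} and for stochastic models \cite{CPW}. Deng, Hani and Ma removed the restriction on time in $\R^d$ \cite{DHM1} and on the torus \cite{DHM2}, where they also derived fluid equations. Short-range potentials in the whole space were then treated in \cite{OAI,DJW}. None of these long-time results allows a boundary, so they cannot be combined with \cite{Wu,OW}. We supply the missing step for in-flow boundary.

Several ingredients of our proof come from these works. The correlation errors $E_n$ are those of \cite{PS}. Following them through time layers, with polylogarithmic cutoffs, is the strategy of \cite{DHM1}. The use of one Gaussian bound for all layers, and the successive exposure of bounded subtrees in place of a cutting algorithm, appear in \cite{OAI}. Integration over relative translations of clusters is taken from \cite{BGSS}. Lemma \ref{impulse} belongs to a family of estimates going back to \cite{Vaserstein,Illner}.

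We add three things. The first is an exact expansion for the open system (Section 2), together with a comparison argument in $L^1$ which never modifies the dynamics (Section 5). The second is an estimate on dense configurations which survives the loss of translation invariance at the wall and needs no bound on the number of collisions (Lemma \ref{crowding}). The third is a non-degeneracy estimate in phase space (Lemma \ref{nondegenerate}), which dispenses with any regularity of $f$. This matters because solutions in non-convex domains are in general discontinuous \cite{Kim}.

\subsection{Main Theorem}

\begin{theorem}\label{main 1}
Let $\Omega$ be a bounded Lipschitz domain, and let $\kappa,T>0$ be arbitrary. Suppose (\ref{boltzmann}) has a solution $f$ on $[0,T]$ satisfying (\ref{gaussian}). Then for all $t\in(0,T]$, $n\ge1$ and $q\ge0$,
\begin{equation}\label{chaos}
\lim_{\e\to0}\int_{(\Omega\times\R^3)^n}\big(1+\abs{v_1}+\dots+\abs{v_n}\big)^q\abs{f_n^{\e}(t)-f(t)^{\otimes n}}\ud Z_n=0 .
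\end{equation}
Moreover, $\int\phi\ud\pi_t^{\e}\to\int\phi f(t)\ud x\ud v$ in mean square, for every measurable $\phi$ of at most polynomial growth in $v$.
\end{theorem}

A stationary solution satisfying (\ref{gaussian}) meets the hypothesis for every $T$. Let $M(v)=(2\pi)^{-3/2}\ue^{-\abs{v}^2/2}$ and $\chi(v)=\big(1,v,(\abs{v}^2-3)/3\big)$.

\begin{theorem}\label{main 2}
Let $\Omega$ be a bounded $C^3$ domain and let $f_b=M+\kappa\sqrt M\,h\ge0$, with $h$ small as in Theorem \ref{cited}. Take for $f_0$ the stationary solution given by that theorem. Then for any choice of times $t_\kappa>0$ and any bounded measurable $\psi$ on $\Omega$,
\begin{equation}
\lim_{\kappa\to0}\lim_{\e\to0}\EE\abs{\frac1\kappa\int\psi(x)\chi(v)\big(\mathrm{d}\pi^{\e}_{t_\kappa}-M\ud x\ud v\big)-\int_\Omega\psi\,(\rho,u,\vartheta)\ud x}^2=0 .
\end{equation}
Here $(\rho,u,\vartheta)$ solves the steady Navier-Stokes-Fourier system
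\begin{equation}\label{nsf}
u\cdot\nabla u-\gamma_1\Delta u+\nabla P=0,\qquad\nabla\cdot u=0,\qquad u\cdot\nabla\vartheta-\gamma_2\Delta\vartheta=0,\qquad\nabla(\rho+\vartheta)=0,
\end{equation}
with constants $\gamma_1,\gamma_2>0$ and with the boundary values determined from $h$ by the Milne problem.
\end{theorem}

\begin{remark}
The times $t_\kappa$ may exceed the viscous time $\kappa^{-1}$ by any amount. However, $\e$ tends to $0$ first, and we obtain no rate. We do not treat the opposite order, in which $t\to\infty$ at fixed $\e$.
\end{remark}

\subsection{Notation and Structure of This Paper}

Dividing $f$, $f_0$ and $f_b$ by $\kappa$, we may take $\kappa=1$ and $\mu=\e^{-2}$ until Section 6. We fix $t\in(0,T]$ and a large integer $K$, and set $\tau=t/K\le1$. The \emph{grid times} are $t_k=k\tau$. Layer $k$ is $(t_{k-1},t_k]$, except that the first layer also contains the births at time $0$. Thus $\Omega$ is empty before the first layer. Accordingly we put $f^k=f(t_k)$ for $k\ge1$, and $f^0=0$. The restriction of $\lambda$ to layer $k$ is $\lambda_k$. Constants $C$ may depend on $\Omega,A,\beta,T$. From Section 4 on they may also depend on $t$ and $K$, unless we say otherwise. We always assume $\e$ small.

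Section 2 describes the dynamics in one layer. Section 3 constructs approximate correlation functions and bounds them by diagrams, which are estimated in Section 4. Theorem \ref{main 1} is proved in Section 5 and Theorem \ref{main 2} in Section 6.

\section{Hard-Sphere Dynamics in One Layer}

\subsection{Preliminaries}

We identify a free motion $s\mapsto x+sv$ with $(x,v)\in\R^6$, and use three classical facts.
\begin{enumerate}
\item[(P1)] Free motions crossing $\partial\Omega$ have Lebesgue element $\abs{v\cdot\vec n}\ud s\ud S\ud v$.
\item[(P2)] Free motions which at time $s$ have position $\e\omega$ relative to a given free motion of velocity $v$ have Lebesgue element $\e^2\abs{\omega\cdot(u-v)}\ud s\ud\omega\ud u$.
\item[(P3)] Elastic scattering preserves Lebesgue measure on pairs of free motions.
\end{enumerate}
Finitely many spheres in $\R^3$ collide finitely many times \cite{Vaserstein,Illner}. Hence every trajectory below is produced by finitely many births, scatterings and deletions. By (P1)--(P3), grazing collisions and accidental coincidences of event times occur only on null sets, as in \cite{Alexander}, and we discard them. For the same reason the correlation functions are densities.

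\begin{lemma}\label{impulse}
Consider at most $N$ hard spheres in $\R^3$ with $\sum\abs{v_i}^2\le V^2$. The sum of $\abs{\omega\cdot(v_i-v_j)}$ over all their collisions is at most $N^2V$.
\end{lemma}
\begin{proof}
Let $\mathcal M=\sum_{i<j}(v_i-v_j)\cdot\frac{x_i-x_j}{\abs{x_i-x_j}}$, so that $\abs{\mathcal M}\le N^2V$. Since $x\mapsto\abs{x}$ is convex, $\mathcal M$ does not decrease during free flight. At a collision with $\omega=(x_i-x_j)/\e$ and $b=\abs{\omega\cdot(v_i-v_j)}$, the velocities $v_i$ and $v_j$ change by $b\omega$ and $-b\omega$. The term $(i,j)$ increases by $2b$. For each other sphere $l$, the terms $(i,l)$ and $(j,l)$ together change by
\[
\frac b\e\,(x_i-x_j)\cdot\Big(\frac{x_i-x_l}{\abs{x_i-x_l}}-\frac{x_j-x_l}{\abs{x_j-x_l}}\Big),
\]
which is non-negative, again by convexity.
\end{proof}

\subsection{Forward Histories}

Let $\mathcal S$ be the set of spheres which are present at $t_{k-1}$ or born in layer $k$. In a \emph{history} of $B\subset\mathcal S$, the spheres of $B$ move by themselves, and at each contact one of five actions is chosen:
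\begin{itemize}
\item scatter;
\item scatter, then erase one of the two spheres (two choices);
\item erase one of the two spheres without scattering (two choices).
\end{itemize}
Each action of the last kind contributes a factor $-1$ to the sign of the history. The spheres not erased by time $t_k$ are the \emph{survivors}.

A history is \emph{admissible} if no sphere meets (R1) or (R2) before being erased. In (R2) all births of $\mathcal S$ count, whether or not they belong to $B$. A history with at least one contact and exactly one survivor is \emph{relaxed} if it is admissible up to its last contact. After that contact the survivor moves freely in $\R^3$.

Fix a function $\phi$ of $n$ phase points with $\abs{\phi}\le1$. Let $U$ be the sum of $\phi$ over ordered $n$-tuples of distinct spheres present at $t_k$. Let $\Phi(B)$ be the sum of the sign times $\phi(\text{survivors})$, over admissible histories of $B$ with $n$ survivors and over orderings of the survivors. Let $\Phi^\sharp(B)$ be the number of terms in this sum.

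\begin{lemma}\label{identity}
We have $U=\sum_{B\subset\mathcal S}\Phi(B)$ and $\abs{\Phi(B)}\le2^{\abs{B}}\abs{B}^n$.
\end{lemma}
\begin{proof}
Attach a commuting variable to each pair consisting of a sphere and a free motion. Represent a history which is admissible up to time $s$ by its sign times the product of the current variables of its unerased spheres. A sphere not yet born carries its initial free motion. We claim that the sum over all $B$ and all histories equals
\[
\prod_i\big(1+X_i(s)\big),
\]
where $i$ runs over the spheres not yet removed in the true dynamics, and $X_i(s)$ is the variable of the true motion.

This holds at the start of the layer. The evolution of a monomial depends only on that monomial, so it suffices to follow the monomials of the product. They change only at events of the true dynamics. A removal replaces $X_i$ by $0$. A collision leaves monomials not containing $X_iX_j$ unchanged, and acts by
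\[
X_iX_j\mapsto X_i'X_j'+X_i'+X_j'-X_i-X_j .
\]
It therefore turns $(1+X_i)(1+X_j)$ into $(1+X_i')(1+X_j')$. This proves the claim, and its part of degree $n$ is the identity.

The same argument applies to the dynamics of $B$ alone, with all births of $\mathcal S$ kept in (R2). It gives $U(B)=\sum_{B'\subset B}\Phi(B')$ with $\abs{U(B)}\le\abs{B}^n$. M\"obius inversion yields the bound.
\end{proof}

\subsection{Backward Trees}

Start at time $t_k$ from $n$ non-overlapping \emph{roots} $Z_n\in(\Omega\times\R^3)^n$, and run the hard-sphere flow backward. Each of $m$ \emph{created particles} $a$ has a time $s_a$ in the layer, a parent $p(a)$, a sign $\sigma_a$, a direction $\omega_a\in\mathbb S^2$ and a velocity $v_a$. At time $s_a$ it is placed at $x_{p(a)}+\e\omega_a$ with velocity $v_a$. Put
\[
b_a=\omega_a\cdot(v_a-v_{p(a)}),
\]
where $v_{p(a)}$ is the current velocity of the parent. If $\sigma_a=+$, the pair is scattered at once. The construction is \emph{valid} if, at each creation, the parent is alive, $\sigma_ab_a>0$, and the new sphere has its center in $\Omega$ and overlaps no other. A root and its descendants form a \emph{tree}.

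A particle which reaches $\partial\Omega$ or time $0$ stops there, with \emph{stopping factor} $f_b$ or $f_0$. The \emph{shadow} is the set of $(s,x,v)$ such that $x$ is within distance $\e$ of a particle alive at time $s$. For a valid construction define
\begin{equation}\label{weight}
w=\ue^{-\mu\lambda_k(\text{shadow})}\prod_ab_a\prod(\text{stopping factors}),
\end{equation}
and set $w=0$ otherwise. For a sequence $G=(G_j)_{j\ge0}$ of symmetric functions, define
\begin{equation}
\QQ_{n,m}^k[G](Z_n)=\frac1{m!}\sum_{p,\sigma}\int w\,G_j\big(Z_j(t_{k-1})\big)\prod_a\ud s_a\ud\omega_a\ud v_a ,
\end{equation}
where $Z_j(t_{k-1})$ lists the particles which have not stopped. For $k=1$ there are none. We write $\abs{\QQ}$ for the operator with weight $\abs{w}$. In the \emph{relaxed} version of $\abs{\QQ}$ we have $n=1$ and $m\ge1$, the shadow is dropped, and the root ranges over $\R^6$. The root ignores $\partial\Omega$ until the first creation, at which time it must lie in $\Omega$.

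For a function $\Psi(B)$, which may also depend on the births, put
\begin{equation}
\br{G,\Psi}_N=\sum_{j\le N}\frac{\mu^j}{j!}\int G_j(Z_j)\ \EE\sum_{\abs{B'}=N-j}\Psi(Z_j\cup B')\ud Z_j .
\end{equation}
Here $B'$ ranges over sets of births of layer $k$, and $Z_j$ over non-overlapping configurations. These births are independent of the state at $t_{k-1}$. Hence, if $G$ is the sequence of true correlation functions at the start of the layer, then $\br{G,\Psi}_N=\EE\sum_{\abs{B}=N}\Psi(B)$. In general,
\begin{equation}\label{crude}
\abs{\br{G,\Psi}_N}\le(C\mu)^N\sup\abs{\Psi}\ \max_{j\le N}\nm{G_j}_{L^1}.
\end{equation}

\begin{lemma}\label{duality}
Whenever the second expression is finite,
\[
\br{G,\Phi}_{n+m}=\mu^n\int\phi\,\QQ^k_{n,m}[G],\qquad
\br{\abs{G},\Phi^\sharp}_{n+m}=\mu^n\int\abs{\QQ}^k_{n,m}[\abs{G}].
\]
For the number of relaxed histories, the second formula holds as an upper bound with the relaxed operator.
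\end{lemma}
\begin{proof}
By Mecke's formula \cite{LP}, the sum over $B'$ becomes an integral against powers of $\mu\lambda_k$, and the remaining births form an independent Poisson process. They avoid the shadow with probability $\ue^{-\mu\lambda_k(\text{shadow})}$.

Read backward, a history is a valid construction. Survivors are roots and erasures are creations, with $\sigma_a=+$ exactly when the pair was scattered. This correspondence is one-to-one. Applying (P2) at creations and (P3) at scatterings, Lebesgue measure on the initial free motions becomes
\begin{equation}\label{jacobian}
\ud Z_n\prod_a\e^2\abs{b_a}\ud s_a\ud\omega_a\ud v_a .
\end{equation}
By (P1), the densities of the births are the stopping factors. Finally, there are $N!/m!$ ways to choose the ordered roots among $N=n+m$ labels, and $\mu^N\e^{2m}=\mu^n$.
\end{proof}

Throughout, the \emph{energy} of a construction is
\[
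\en=\sum_{\text{roots}}\abs{v_i}^2+\sum_a\abs{v_a}^2 .
\]
It does not depend on $p$ or $\sigma$. It equals the sum of $\abs{v}^2$ over the end points of all particles, and it bounds that sum over the particles alive at any time.

Suppose at most $N\ge m$ particles are alive in a layer, and let $0<\theta'\le1$. At each creation,
\[
\sum_{p(a)}\abs{b_a}\le N\abs{v_a}+\sqrt{N\en}\le\frac{2N}{\sqrt{\theta'}}\,(1+\abs{v_a})\,\ue^{\theta'\en/N}.
\]
We sum over the parents, starting with the last creation, and use $N^m\le\ue^Nm!$. This gives
\begin{equation}\label{layer}
\frac1{m!}\sum_{p,\sigma}\int\id_{\text{valid}}\prod_a\abs{b_a}\ud s_a\ud\omega_a\le\ue^{N}\Big(\frac{C\tau}{\sqrt{\theta'}}\Big)^m\ue^{\theta'\en}\prod_a(1+\abs{v_a}).
\end{equation}

\section{Asymptotic Analysis}

\subsection{One-Particle Expansion}

Define
\begin{equation}
g^k=\sum_{m\ge0}\QQ^k_{1,m}\big[\big((f^{k-1})^{\otimes j}\big)_j\big],\qquad e^k=g^k-f^k .
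\end{equation}

\begin{lemma}\label{consistency}
There are $\tau_0>0$ and $A_1\ge\max(1,A)$, depending only on $A$ and $\beta$, such that for $\tau\le\tau_0$,
\[
\abs{e^k}\le A_1\ue^{-\beta\abs{v}^2/2},\qquad\lim_{\e\to0}\nm{e^k}_{L^1}=0 .
\]
\end{lemma}
\begin{proof}
The factors at the end points have product at most $A^{m+1}\ue^{-\beta\en}$. By (\ref{layer}), the $m$-th term of $g^k$ is at most $C(C\tau)^m\ue^{-\beta\abs{v}^2/2}$, even with $\abs{w}$ in place of $w$. This proves the first claim.

Iterating the mild form of (\ref{boltzmann}) expresses $f^k$ by the same series with $\e=0$, without shadow and without collisions other than those at creations. The remainder tends to zero by the same bound. It therefore suffices to prove convergence of each term.

Fix all parameters except the position $x$ of the root. For almost every choice, the straight segments of the tree with $\e=0$ meet only at creations, and do so with distinct velocities. For small $\e$ there is then no further collision. Each segment is a translate of the limiting one by a vector of size $O(\e)$ which does not depend on $x$. Apart from the shadow, the integrand is a finite product of bounded measurable functions of such translates of $x$. By continuity of translations it converges in $L^1(\Omega)$.

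Finally, $\mu\lambda_k(\text{shadow})$ is at most $C(m+1)\e$ plus $C$ times the total time spent by the particles within distance $\e$ of $\partial\Omega$. This tends to zero for almost every $x$. Dominated convergence completes the proof.
\end{proof}

\subsection{Construction of Approximate Correlation Functions}

Let
\[
L=\lceil\log\mu\rceil^{7^K}.
\]
Set $E^k_0=1$ for all $k$, and $E^0_n=0$ for $n\ge1$. A subscript $J\subset[n]=\{1,\dots,n\}$ indicates evaluation at $(z_i)_{i\in J}$. Define recursively
\begin{align}
F_n^k&=\sum_{J\subset[n]}E_J^k\prod_{i\notin J}f^k(z_i),\qquad\qquad
\tilde F_n^k=\sum_{m\ge0}\QQ^k_{n,m}[F^{k-1}],\label{def F}\\
E_n^k&=\id_{\{n\le L\}}\sum_{J\subset[n]}\tilde F_J^k\prod_{i\notin J}\big(-f^k(z_i)\big),\label{def E}
\end{align}
with $\tilde F^k_0=1$. Absolute convergence follows, by induction on $k$, from Theorem \ref{diagram estimate} below. The functions $F^k_n$ need not be positive. By M\"obius inversion they satisfy the first $L$ equations of the hierarchy exactly:
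\begin{equation}\label{hierarchy}
F_n^k=\sum_{m\ge0}\QQ^k_{n,m}[F^{k-1}]\qquad\text{for }n\le L .
\end{equation}

Insert the definition of $F^{k-1}$ into $\tilde F^k$. Each particle alive at $t_{k-1}$ then either receives the factor $f^{k-1}$ or is an argument of $E^{k-1}$. In the second case we call it \emph{correlated}. Two trees \emph{touch} if two of their particles, one from each, are at some time at distance at most $2\e$.

\begin{lemma}\label{one step}
The function $\abs{E_n^k}$ is bounded by $2^n$ times a sum over partitions $[n]=R\cup H\cup D$. In each term, the roots in $R$ carry the factor $\abs{e^k}$, the trees of $H$ evolve jointly, and each tree of $D$ evolves alone. All weights and factors are taken in absolute value. The integral is restricted by the condition
\begin{equation}\label{touch}
\text{every tree with no correlated particle at $t_{k-1}$ touches another tree.}
\end{equation}
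\end{lemma}
\begin{proof}
The measure on the parameters, including the factor $1/m!$, is a product over the trees. In $\tilde F^k_J$, call a tree detached if it has no correlated particle and touches no other tree. A detached tree moves as if it were alone, and its shadow is disjoint from the other shadows. Thus the weight factorizes, and
\[
\tilde F_J^k=\sum_{H\subset J}\int\ud\mathfrak m_H\prod_{i\in J\setminus H}\ud\mathfrak m_i\ I(J\setminus H).
\]
Here $\mathfrak m_H$ is the signed weight of the joint constructions on $H$ with no detached tree. The weight of a single tree at $z_i$ with no correlated particle is $\mathfrak m_i$, and its total mass is $g^k(z_i)$. The function $I(D')$ is the indicator that no tree of $D'$ touches another tree of $D'\cup H$.

Substituting $-f^k=e^k-g^k$ in (\ref{def E}), we obtain for $n\le L$
\[
E_n^k=\sum_{R,H,D}\ \prod_{i\in R}e^k(z_i)\int\ud\mathfrak m_H\prod_{i\in D}\ud\mathfrak m_i\sum_{D'\subset D}(-1)^{\abs{D\setminus D'}}I(D').
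\]
The last sum is at most $2^n$ in absolute value. It vanishes if some tree of $D$ touches no other tree of $D\cup H$.
\end{proof}

\subsection{Diagrams}

Iterating Lemma \ref{one step} leads to the following object. A \emph{diagram} is a backward construction on $[0,t_k]$ with $n$ roots and $m$ created particles. We write $N=n+m$. At each grid time $t_j$ with $1\le j\le k$, every living particle receives one of four labels:
\begin{itemize}
\item $\mathsf f$ or $\mathsf e$: it stops, with factor $f^j$ or $\abs{e^j}$ respectively;
\item \emph{joint} or \emph{solo}: it continues, and heads a tree of layer $j$.
\end{itemize}
In each layer, two particles \emph{interact} if they belong to the same tree or to two joint trees. Other pairs pass through each other. Validity is defined as before, with overlaps forbidden only for interacting pairs.

A particle is correlated at $t_j$ if its label is not $\mathsf f$. Let $n_j$ be the number of such particles, with $n_0=0$. Layer $j$ is \emph{constrained} if we require $n_j\le L$ and impose (\ref{touch}) in that layer. We use two kinds of diagrams.
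\begin{itemize}
\item In an \emph{error diagram}, all roots are correlated and all layers are constrained.
\item In an \emph{open diagram}, all roots are joint and the layers $j<k$ are constrained. The top layer may be ordinary or relaxed.
\end{itemize}
Let $\theta=\min(1,\beta/16)$. For each kind define
\begin{equation}
I_{n,m}=\frac1{m!}\sum_{p,\sigma,\text{labels}}\int\id_{\text{valid}}\ \ue^{\theta\sum_{\text{roots}}\abs{v_i}^2}\prod_j2^{n_j}\prod(\text{stopping factors})\ud Z_n\prod_a\abs{b_a}\ud s_a\ud\omega_a\ud v_a .
\end{equation}
By Lemma \ref{one step} and (\ref{def F}),
\begin{equation}\label{majorant}
\int\ue^{\theta\sum\abs{v_i}^2}\abs{E_n^k}\le\sum_mI^{\rm err}_{n,m},\qquad
\int\abs{\QQ}^k_{n,m}\big[\abs{F^{k-1}}\big]\le I^{\rm open}_{n,m}.
\end{equation}

\begin{theorem}\label{diagram estimate}
There are $K$ and $C_1$ such that, for $\e$ small and all $k\le K$, $n\ge1$, $m\ge0$,
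\[
I^{\rm err}_{n,m}+I^{\rm open}_{n,m}\le C_1^n2^{-m}.
\]
Moreover, $I^{\rm err}_{n,m}\to0$ as $\e\to0$ for fixed $n$ and $m$.
\end{theorem}

\section{Estimates of Diagrams}

In Sections 4.1 and 4.2 we fix $K$, $k$, $n$, $m$, the signs, and a label for every particle at every grid time. A label is used only if the particle is alive. We choose the remaining parameters independently at random:
\begin{itemize}
\item $p(a)$ is uniform on $[N]$, $s_a$ on $(0,t_k)$, and $\omega_a$ on $\mathbb S^2$;
\item all velocities have density proportional to $\ue^{-\theta\abs{v}^2}$;
\item the positions of the roots have density proportional to $\ue^{-\theta\abs{x}^2/2}$.
\end{itemize}
In this section $\PP$ and $\EE$ refer to this law. The words ``earlier'' and ``first'' refer to the order of the backward construction.

We assume $N\le\abs{\log\e}^{q_0}$ for a fixed $q_0$, and put
\begin{equation}
V=\abs{\log\e}^{q_0+1},\qquad r=\e^{3/4},\qquad\ell=\frac r{4V}.
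\end{equation}
In a valid diagram each root is within distance $\abs{v_i}$ of $\Omega$. If $\en\le V^2$, all speeds are at most $V$.

\subsection{Preliminaries}

We will use the following fact twice. Suppose that $c$ points of a finite set each have another point of the set within distance $r$. Then
\begin{equation}\label{matching}
\text{there are at least $c/4$ disjoint pairs of points at distance at most $2r$.}
\end{equation}
Indeed, take a maximal family of such pairs. Each unpaired point among the $c$ has a paired point within distance $r$, and two unpaired points cannot share it.

Let $c(s)$ be the number of particles alive at time $s$ which have another living particle within distance $r$.

\begin{lemma}\label{crowding}
For every $s\in(0,t_k]$ and $\nu>0$,
\[
\PP\big(\text{valid down to time }s,\ \en\le V^2,\ c(s)\ge\nu N\big)\le V^{CN}\e^{\nu N/80}.
\]
The same bound holds conditionally on $s_a=s$ for one given $a$, with $c(s)$ counted just before that creation.
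\end{lemma}
\begin{proof}
\ \\
Step 1: Reduction to a forward integral.\\
Fix $p$, the set of the $m'$ particles with $s_a>s$, and the layers in which they are created. This determines which pairs interact in each layer. By (\ref{matching}) we may also fix $R=\lceil\nu N/4\rceil$ disjoint pairs at distance at most $2r$ at time $s$. There are at most $V^{CN}$ choices in all. Call the resulting event $\mathcal A$.

Given the earlier variables and $\omega_a$, the variable $b_a$ is Gaussian with fixed variance. Hence $\EE\big[\id_{\mathcal A}\prod\abs{b_a}^{-1/2}\big]\le C^N$, where the product is over the $m'$ creations. By H\"older's inequality it suffices to show that
\begin{equation}\label{forward}
\EE\Big[\id_{\mathcal A}\prod b_a^2\Big]\le V^{CN}\e^{R/4}.
\end{equation}
Read the diagram forward in time from $s$ to $t_k$, so that creations become erasures. By (\ref{jacobian}), the left side of (\ref{forward}) is at most
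\begin{equation}\label{forward 2}
C^N\mu^{m'}\int\sum_{\text{histories}}\ \prod_{\text{erasures}}\abs{b}\ \ud(\text{initial free motions}).
\end{equation}

\step{2: Removal of the boundary}
We enlarge (\ref{forward 2}) by forgetting where and when the unpaired particles appear. Such a particle is \emph{dormant} until its first contact, which may be any meeting of its free motion with another particle. Paired particles are awake from time $s$ on. Two awake particles which interact must have a contact whenever they meet. These rules are invariant under translations.

Start with $n+m'-R$ groups, namely the $R$ pairs and the remaining single particles. Merge two groups whenever they have a contact. Call a contact \emph{special} if it merges two groups or erases a particle. A dormant particle forms a group by itself, so its first contact is special. Between special contacts, each group therefore follows a determined autonomous motion. There are at most $2N$ special contacts. We fix their order, their particles and their actions, at a cost $V^{CN}$.

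\step{3: Integration}
Describe each group by a translation and by internal variables. Initially the internal variables are the velocities and the relative positions of the pairs. Their total volume is at most $V^{CN}r^{3R}$. We now go through the special contacts in order.

Suppose particles $i$ and $j$ merge two groups. Given the internal variables of both groups, a contact at time $s'$ with direction $\omega$ occurs when their relative translation equals $x_i(s')-x_j(s')+\e\omega$. By the area formula, the integral over this translation of the number of possible contacts is
\[
\iint\e^2\abs{\omega\cdot(v_i-v_j)}\ud s'\ud\omega\le C\e^2V .
\]
The relative translation becomes an internal variable of the new group. If the contact is also an erasure, we bound its factor $\abs{b}$ by $2V$.

Suppose next that an erasure takes place inside a group. We must sum over the collisions of the autonomous motion at which it could occur. Each one has weight $\abs{b}$. By Lemma \ref{impulse}, applied in each layer to each class of interacting particles, the sum is at most $KN^2V$.

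At time $t_k$ every group contains a root. Its translation therefore ranges over a set of volume $CV^3$, and at least $m'-R$ mergers have occurred. Altogether, (\ref{forward 2}) is at most
\[
V^{CN}\mu^{m'}r^{3R}\e^{2(m'-R)}=V^{CN}\e^{R/4}.
\]
Conditioning on $s_a=s$ only means that $a$ is not among the $m'$ particles.
\end{proof}

\begin{lemma}\label{aiming}
Let $y\in\R^3$ and let $\Gamma$ be a $V$-Lipschitz curve defined on a subinterval of $[\ell,T]$. Suppose the random vector $u$ has one of the following forms:
\begin{enumerate}
\item[(i)] $u$ is a fixed vector plus the orthogonal projection of $v_a$ on a fixed plane;
\item[(ii)] $u=v+\big(\omega_a\cdot(v_a-v)\big)\omega_a$ for a fixed $v$.
\end{enumerate}
Then $\PP\big(\abs{u}\le V\text{ and }\abs{y-su-\Gamma(s)}\le2\e\text{ for some }s\big)\le\e^{1/9}$.
\end{lemma}
\begin{proof}
Put $\varrho=\e/\ell=4V\e^{1/4}$. Split $[\ell,T]$ into at most $CV\varrho^{-1}\abs{\log\e}$ intervals of relative length $\varrho/V$. Two velocities satisfying the condition at times in the same interval differ by at most $C\varrho$. In case (i), a ball of radius $C\varrho$ has probability at most $C\varrho^2$. In case (ii), $u$ has density at most $C\abs{u-v}^{-2}$. The same bound for a ball then holds outside the event $\abs{u-v}\le\varrho^{1/2}$, which has probability at most $C\varrho^{1/2}$. The total is at most $C\varrho^{1/2}+CV\varrho\abs{\log\e}\le\e^{1/9}$.
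\end{proof}

The \emph{family} of a particle consists of that particle, called the \emph{head}, and all its descendants under $p$. In the \emph{free evolution} of a family we perform its creations, and ignore all other collisions, all stopping rules and all conditions of validity.

If the head is a root, the \emph{private velocities} of the family are the $v_a$ of its created members together with the phase point of the root. If the head $a$ is created, they are the velocity parameters of the other members together with the component of $v_a$ orthogonal to $\omega_a$. This component has no effect on the deflection of $p(a)$. The phase point of $p(a)$ just before the creation is the \emph{anchor} of the family. A member is \emph{deep} if the head is a root, or if its parent and its grandparent both belong to the family.

\begin{lemma}\label{nondegenerate}
Consider a family with at most $S$ members. Suppose its creation times are at least $d$ apart, and any three of its directions have determinant at least $d$ in absolute value. Fix the anchor and all parameters other than the private velocities. Then in the free evolution, the phase point of a deep member, at any given time at which it exists, has a density on $\R^6$ bounded by $C(d,S)$.
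\end{lemma}
\begin{proof}
Let $s$ be the given time, and follow the line of descent from the head to the member. Let $s_1\ge\dots\ge s_J\ge s$, with $J\le S$, be the times at which the velocity along this line is set or changed. The successive velocities satisfy
\[
u_j=(\mathrm{Id}-\Pi_j)u_{j-1}+\Pi_jv_{a_j}.
\]
When the line passes to a new particle, $\Pi_j=\mathrm{Id}$ if $\sigma=-$ and $\Pi_j=\mathrm{Id}-\omega\otimes\omega$ if $\sigma=+$. When it stays on a deflected parent, $\Pi_j=\omega\otimes\omega$. At the first step, $u_1$ is a constant plus $\Pi_1v_{a_1}$, where $\Pi_1=\mathrm{Id}-\omega\otimes\omega$ for a created head and $\Pi_1=\mathrm{Id}$ for a root.

With $s_{J+1}=s$, the phase point is $v=u_J$ and $x=y-\sum_j(s_j-s_{j+1})u_j$. Here $y$ is a constant, plus the position of the head if the head is a root. So $(x,v)$ is Gaussian, and its covariance depends neither on $\e$ nor on the anchor. For a created head, the variance of $\xi\cdot x+\xi'\cdot v$ is $(2\theta)^{-1}\sum_j\abs{\Pi_jc_j}^2$, where
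\[
c_J=\xi'-(s_J-s)\xi,\qquad c_{j-1}=(\mathrm{Id}-\Pi_j)c_j-(s_{j-1}-s_j)\xi .
\]
If the variance vanishes, then $\Pi_jc_j=0$ and $c_j=\xi'-(s_j-s)\xi$ for all $j$. At the creations of the member, its parent and its grandparent, $c_j$ is therefore parallel to the corresponding direction $\omega$. These three directions are linearly independent, while the middle $c_j$ is a strict convex combination of the other two. Hence all three $c_j$ vanish, and $\xi=\xi'=0$.

For a root, the variance has the additional term $\abs{\xi}^2/\theta$. If it vanishes, then $\xi=0$, and $\xi'=c_1=0$ because $\Pi_1=\mathrm{Id}$.

The covariance is thus positive definite. For each of the finitely many patterns, it is continuous on the compact set of times and directions allowed by the hypothesis. Its determinant is therefore bounded below.
\end{proof}

\subsection{Estimates of Recollisions}

Let $X\subset\R^6$ be a Borel set. A particle is \emph{marked} if it comes within distance $2\e$ of a particle of another tree of the current layer, or if it is alive at a grid time with phase point in $X$.

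\begin{theorem}\label{marked}
For all $\eta,\delta\in(0,1)$ there is $\zeta>0$ with the following property. For $\e$ small, all $1\le N\le\abs{\log\e}^{q_0}$, and all $X$ of measure at most $\zeta$,
\[
\PP\big(\text{valid, and at least $\eta N$ particles are marked}\big)\le\delta^N ,
\]
uniformly in the fixed signs and labels.
\end{theorem}
\begin{proof}
We discard fewer than twenty events, each of probability at most $(\delta/20)^N$. We call such events negligible. Since $\PP(\en>V^2)\le C^N\ue^{-\theta V^2/2}$, we may assume $\en\le V^2$. For any fixed $c>0$, a bound $V^{CN}\e^{cN}$ is negligible for small $\e$.

\step{1: Decomposition into pieces}
Let the \emph{trunk} be the set of particles whose families have more than $S$ members. It contains at most $N/S$ roots. Given a forest $p$, validity requires each created particle to be created earlier than its descendants. By the hook length formula for forests, this has probability $\prod_a\abs{\text{family of }a}^{-1}$. Hence, for any $c_0>0$, we can choose $S$ so that a valid diagram whose trunk has more than $c_0N$ particles is negligible.

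For $c,c'\in(0,1)$, the probability that some set of at most $c'N$ particles has at least $cN$ children is at most $4^N(c')^{cN}$. We apply this twice and choose $c_0$ small. Outside negligible events, the trunk, its children and its grandchildren then contain at most $\eta N/2$ particles. This fixes $S$.

The maximal families with at most $S$ members are called \emph{pieces}. They partition the complement of the trunk. Every particle not counted above is a deep member of its piece. Put $\eta'=\eta/(10S)$. It remains to show that fewer than $5\eta'N$ pieces contain a marked deep member.

\step{2: Irregular pieces}
A piece is \emph{irregular} if one of the following holds.
\begin{enumerate}
\item[(a)] One of its creation times is within $d$ of a grid time or of another of its creation times, or three of its directions have determinant less than $d$ in absolute value.
\item[(b)] One of its creation times is within $\ell$ of any other creation time.
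\item[(c)] It contains a root which has another root within distance $r$ at time $t_k$, or it contains a created particle $a$ whose parent has another particle within distance $r$ just before $a$ is created.
\end{enumerate}
We show that each type has fewer than $\eta'N$ pieces, outside negligible events.

Given $p$, the events (a) are independent for different pieces, and their probabilities tend to zero uniformly as $d\to0$. We fix $d$ so that type (a) is under control. For type (b), (\ref{matching}) gives the bound $(CN^2\ell)^{\lceil\eta'N/4\rceil}$.

For type (c), the roots are handled by Lemma \ref{crowding} with $s=t_k$. For the created particles, fix $\nu>0$. The second part of that lemma shows that the event ``$c(s_a)\ge\nu N$ for some $a$'' is negligible. Now reveal the parents in the order of the construction. As long as $c(s_a)<\nu N$, the conditional probability that $p(a)$ is among the $c(s_a)$ crowded particles is at most $\nu$. The probability of $\eta'N/2$ such choices is at most $2^N\nu^{\eta'N/2}$, which is negligible for small $\nu$.

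\step{3: The first disturbance of a regular piece}
An \emph{encounter} is a time at which two living particles are at distance at most $2\e$. We exclude the pair $\{a,p(a)\}$ during $(s_a-\ell,s_a]$. A piece is \emph{disturbed} when one of its members has an encounter, or a collision other than at a creation. Let $s_P$ be the first such time for the piece $P$, with $s_P=-\infty$ if there is none. Until then $P$ follows its free evolution. Its only effect on the other particles is the deflection of the parent of its head.

Let $P$ be regular and let $a\in P$ be created. Since $r-\e-2V\ell>2\e$, conditions (b) and (c) show that neither $a$ nor $p(a)$ comes within $2\e$ of a third particle during $[s_a-\ell,s_a]$. In that interval both move in straight lines, away from each other. Similarly, a root of $P$ has no encounter during $[t_k-\ell,t_k]$. Indeed, by (a) it has no child in that interval, and all other particles stay at distance at least $r-2V\ell-N\e$ from it.

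Thus the first disturbance of $P$ is an encounter, and each member of $P$ involved in it has been moving in a straight line for a time at least $\ell$. The partner in this encounter belongs to the trunk, to $P$, or to a piece $P'$ with $s_{P'}\ge s_P$.

\step{4: Successive exposure of the pieces}
Order all pieces as $P_1,P_2,\dots$ by decreasing $s_P$. Break ties by a fixed numbering of the pieces, taken either in increasing or in decreasing order. For one of these two rules, at least half of the disturbed regular pieces have their partner in the trunk, in the same piece, or in a preceding piece.

Let the private variables of a piece be its private velocities together with the directions of its members other than the head. Condition on all other variables. The private variables of different pieces are then independent.

Fix an ordering. Let $\Sigma_i$ be the construction from which $P_i,P_{i+1},\dots$ are deleted, keeping the deflections which their heads impose on their parents. We stop $\Sigma_i$ if it ceases to be valid or if a speed exceeds $V$. It depends only on the private variables of $P_1,\dots,P_{i-1}$. If the fixed ordering is the actual one, then $\Sigma_i$ agrees with the diagram down to time $s_{P_i}$.

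Run the free evolution of $P_i$, using the anchor supplied by $\Sigma_i$ if its head is created. Let $\mathcal H_i$ be the event that a straight segment of this evolution, of speed at most $V$, comes within $2\e$ of one of the following, a time at least $\ell$ after its start:
\begin{itemize}
\item a particle of $\Sigma_i$;
\item another segment of $P_i$, of speed at most $V$, which starts no later in the construction.
\end{itemize}
If two segments start at the same creation, we regard that of the new particle as the later one.

For a segment starting on a new particle $a$, condition on the earlier variables, on $\omega_a$ and on $\omega_a\cdot v_a$. Then the target is fixed, and Lemma \ref{aiming}(i) applies. The same holds for a root, after conditioning on its position and on one component of its velocity. For a segment starting on a deflected parent, condition on the earlier variables and use Lemma \ref{aiming}(ii). Summing over segments and targets,
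\[
\PP\big(\mathcal H_i\ \big|\ \text{private variables of }P_1,\dots,P_{i-1}\big)\le CSN\e^{1/9}\le\e^{1/10}.
\]
The event $\mathcal H_i$ depends only on $P_1,\dots,P_i$. If $\eta'N$ regular pieces are disturbed, then for some ordering at least $\eta'N/2$ of the events $\mathcal H_i$ occur. This has probability at most $N!\,2^N\e^{\eta'N/20}$, which is negligible.

\step{5: Undisturbed pieces}
A member of a regular undisturbed piece never comes within $2\e$ of another tree. Indeed, the only proximity which is not an encounter is that of $a$ and $p(a)$ during $(s_a-\ell,s_a]$. In that case $a$ belongs to the piece, and by (a) the two particles lie in the same tree. So such a member can be marked only through $X$, and it follows the free evolution.

Condition now on all variables except the private velocities. Order the pieces by the starting times of their heads, in the order of the construction. The anchor of a piece depends only on the preceding pieces. Consider a piece which is not of type (a). By Lemma \ref{nondegenerate}, the conditional probability that its free evolution puts a deep member in $X$ at a grid time is at most $C(d,S)\zeta$. The probability that this happens for $\eta'N$ pieces is at most $2^N(C(d,S)\zeta)^{\eta'N}$, which is negligible for small $\zeta$.

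Together with Steps 2 and 4, this leaves fewer than $5\eta'N$ pieces with a marked deep member.
\end{proof}

\subsection{Summation of Diagrams}

\begin{proof}[Proof of Theorem \ref{diagram estimate}]
Let $n_*$ be the maximum of $n_j$ over the constrained layers, with $n_*=0$ if there are none. By Lemma \ref{consistency}, the product of the stopping factors is at most $A_1^N\ue^{-4\theta\en}$.

\step{1: Few correlated particles}
Prescribe the numbers $n_j$, and the number $m_j$ of creations in each layer. At most $n_j+m_j$ particles are alive in layer $j$, and there are at most $4^{n_j+m_j}$ ways to label them at its lower end. Apply (\ref{layer}) in every layer with $\theta'=\theta/K$, and then integrate over the velocities and the roots. These diagrams contribute at most
\[
\prod_jC^{n_j+m_j}\big(C\tau\sqrt K\big)^{m_j}\le C_0^{\,n+Kn_*}\Big(\frac{C_0}{\sqrt K}\Big)^m ,
\]
where $C_0\ge1$ does not depend on $K$. We fix $K$ so that $C_0/\sqrt K\le1/8$ and $\tau\le\min(1,\tau_0)$. We then fix $\eta>0$ with $(\ue C_0)^{K\eta}\le2$.

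There are at most $2^{m+K}$ choices of the $m_j$. There are at most $\ue^{K\eta N}$ choices of the $n_j$ with $n_*\le\eta N$. Hence the diagrams with $n_*\le\eta N$ contribute at most $2^K(2C_0)^n2^{-m}$.

\step{2: Many correlated particles}
We claim that, for any $\eta,\delta>0$ and $\e$ small, the diagrams with $n_*>\eta N$ contribute at most $\delta^N$. For these diagrams $N\le L/\eta$, so Theorem \ref{marked} is available.

Given $\alpha\in(0,1)$, let
\[
X=\bigcup_j\big\{(x,v):\ \abs{e^j(x,v)}>\alpha\ue^{-4\theta\abs{v}^2}\big\}.
\]
By Lemma \ref{consistency}, the velocities in $X$ are bounded independently of $\e$, and the measure of $X$ tends to zero.

Consider the $n_*$ correlated particles at a grid time where the maximum is attained. Each of them has label $\mathsf e$ or heads a tree. By (\ref{touch}), such a tree contains a marked particle, or a particle which is correlated at the next grid time. In the second case we repeat the argument from that particle. Since $n_0=0$, we end at a marked particle or at a particle with label $\mathsf e$. Different starting particles lead to different particles. Therefore either $\eta N/2$ particles are marked, or $\eta N/2$ stopping factors $\abs{e^j}$ are evaluated outside $X$.

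We now express the integral through $\PP$. There are at most $C^N$ choices of signs and labels, and $N^m/m!\le\ue^N$. For each root of a valid diagram, $1\le C\ue^{\theta\abs{v}^2-\theta\abs{x}^2/2}$. The contribution is thus at most
\[
C^N\max_{\sigma,\text{labels}}\EE\Big[\id_{\text{valid}}\ \ue^{-\theta\en}\prod_a\abs{b_a}\ \Big(\id_{\{\text{at least }\eta N/2\text{ marked}\}}+\alpha^{\eta N/2}\Big)\Big].
\]
Averaging $b_a^2$ over a valid choice of $p(a)$ gives at most $2\abs{v_a}^2+2\en/N$. Doing this successively, from the last creation to the first, we find
\[
\EE\Big[\id_{\text{valid}}\ \ue^{-2\theta\en}\prod_ab_a^2\Big]\le C^N .
\]
By Cauchy's inequality and Theorem \ref{marked}, the contribution is at most $C^N(\delta_1^{N/2}+\alpha^{\eta N/2})$, for any $\delta_1>0$ and $\e$ small. The constant $C$ does not depend on $\delta_1$ or $\alpha$, so the claim follows.

\step{3: Conclusion}
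Steps 1 and 2 with $\delta=1/2$ give the first assertion. An error diagram has $n_*\ge n\ge1$. For fixed $N$, Step 2 with $\eta<1/N$ and arbitrary $\delta$ therefore gives the second.
\end{proof}

By (\ref{majorant}), Theorem \ref{diagram estimate} and dominated convergence, each $E_n^K$ with $n\ge1$ tends to zero in the weighted $L^1$ norm. Hence, for fixed $n$,
\begin{equation}\label{F limit}
\lim_{\e\to0}\int\ue^{\theta\sum\abs{v_i}^2}\abs{F_n^K-f(t)^{\otimes n}}\ud Z_n=0 .
\end{equation}

\section{Boltzmann-Grad Limit}

Let $l_k=\lceil\log\mu\rceil^{7^{K-k}}$, so that $l_0=L$ and $l_{k-1}=l_k^7$. For $k\ge1$ write $G^k_n=f_n^{\e}(t_k)$, and let $G^0=F^0$ be the sequence of the empty system.

\begin{theorem}\label{comparison}
For $\e$ small, $0\le k\le K$ and $n\le l_k$, we have $\nm{G_n^k-F_n^k}_{L^1}\le\ue^{-l_k^3}$.
\end{theorem}
\begin{proof}
The case $k=0$ is trivial. Assume the result for $k-1$, and write $l=l_k$ and $\Lambda=l^6$. Fix $n\le l$ and $\abs{\phi}\le1$. Suppose $N\le l^7$ and $\abs{\Psi}\le\mu^N$. Since $\mu\le\ue^l$, the bound (\ref{crude}) and the induction hypothesis give
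\begin{equation}\label{replace}
\abs{\br{G^{k-1}-F^{k-1},\Psi}_N}\le(C\mu^2)^{l^7}\ue^{-l^{21}}\le\ue^{-l^{20}}.
\end{equation}
By Lemma \ref{identity}, this applies to $\Psi=\Phi$ and to $\Psi=\abs{\Phi}$.

\step{1: Exclusion of large histories}
Let $\mathcal B$ be the event that some $B\subset\mathcal S$ with $\Lambda<\abs{B}\le2\Lambda$ has a relaxed history. Take for $\Psi(B)$ the indicator that $B$ has one. We use $\Psi\le1$ in (\ref{replace}). In the term containing $F^{k-1}$ we bound $\Psi$ by the number of relaxed histories. Lemma \ref{duality}, (\ref{majorant}) and Theorem \ref{diagram estimate} then give
\begin{equation}\label{bad}
\PP(\mathcal B)\le\sum_{\Lambda<N\le2\Lambda}\big(\mu C_12^{1-N}+\ue^{-l^{20}}\big)\le2^{-\Lambda/2}.
\end{equation}

We claim that outside $\mathcal B$ we have $\Phi(B)=0$ whenever $\abs{B}>n\Lambda$. In an admissible history, let the past of a sphere at time $s$ be the set of spheres linked to it by a chain of contacts at increasing times up to $s$. The pasts of the $n$ survivors cover $B$, so one of them has more than $\Lambda$ elements. At a contact, two pasts are replaced by their union. Hence the first past with more than $\Lambda$ elements has at most $2\Lambda$.

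Keep only the contact at which this past is formed and the chains of contacts leading to it. Erase each sphere after its last retained contact, except for one of the two spheres in the final contact. At each other retained contact, at least one sphere goes on to a later retained contact. The result is a relaxed history of that past, which proves the claim.

\step{2: Truncation of the expansion}
Let $\mathcal N$ be the total number of births in $[0,T]$. It is a Poisson variable with mean at most $C\mu$. By Lemma \ref{identity} and Step 1,
\[
\Big|U-\sum_{\abs{B}\le l^4}\Phi(B)\Big|\le\sum_{l^4<\abs{B}\le n\Lambda}\abs{\Phi(B)}+2\big(\mu(1+\mathcal N)\big)^{l^4}\id_{\mathcal B}.
\]
We have $\EE(1+\mathcal N)^{2l^4}\le\mu^{4l^4}$. By (\ref{bad}), the last term has expectation at most $2\mu^{3l^4}2^{-\Lambda/4}\le\ue^{-l^5}$.

For the other term we use (\ref{replace}), followed by $\abs{\Phi}\le\Phi^\sharp$ and Lemma \ref{duality}. For $N\le n\Lambda\le l^7$ this gives
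\[
\br{G^{k-1},\abs{\Phi}}_N\le\br{\abs{F^{k-1}},\Phi^\sharp}_N+\ue^{-l^{20}}\le\mu^n(2C_1)^n2^{-N}+\ue^{-l^{20}}.
\]

\step{3: Comparison}
In the terms with $N\le l^4$ we replace $G^{k-1}$ by $F^{k-1}$, using (\ref{replace}) again. By Lemma \ref{duality} and (\ref{hierarchy}), they become a partial sum of the series for $\mu^n\int\phi F_n^k$. The omitted tail is at most $\mu^n(2C_1)^n2^{-l^4}$. Since $\EE U=\mu^n\int\phi\,G_n^k$, we arrive at
\[
\abs{\int\phi\,(G_n^k-F_n^k)}\le2(2C_1)^l2^{-l^4}+\ue^{-l^5}+l^7\ue^{-l^{20}}\le\ue^{-l^3}.
\]
Taking the supremum over $\phi$ closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main 1}]
Fix $n$ and $q$, and let $W=(1+\abs{v_1}+\dots+\abs{v_n})^q$. The number of spheres present and their energy are bounded by those of all the births. Hence $\int W^2f_n^{\e}(t)\le\mu^{C(n,q)}$. By (\ref{F limit}), $\int W^2\abs{F_n^K}$ is bounded. Cauchy's inequality and Theorem \ref{comparison} give
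\[
\int W\abs{f_n^{\e}(t)-F_n^K}\le\mu^{C(n,q)}\ue^{-(\log\mu)^3/2}\to0 .
\]
Together with (\ref{F limit}), this proves (\ref{chaos}). The last assertion follows from (\ref{chaos}) and the identities
\[
\EE\int\phi\ud\pi_t^{\e}=\int\phi f_1^{\e}(t),\qquad
\EE\Big(\int\phi\ud\pi_t^{\e}\Big)^2=\int\phi\otimes\phi\ f_2^{\e}(t)+\frac1\mu\int\phi^2f_1^{\e}(t).\qedhere
\]
\end{proof}

\section{Hydrodynamic Limit}

We restore the Knudsen number. The following statement is contained in \cite[Theorem 1.1]{OW}, where the constant in the collision kernel is to be taken equal to $1/2$.

\begin{theorem}[Ouyang-Wu]\label{cited}
Let $\Omega\subset\R^3$ be a bounded $C^3$ domain. Let $h(x,v)$ be sufficiently small in the Gaussian-weighted $W^{3,\infty}_xW^{1,\infty}_v$ norm on $\gamma_-$ used in \cite{OW}. For all small $\kappa$, the problem
\[
v\cdot\nabla_x\mathfrak F^\kappa=\kappa^{-1}Q[\mathfrak F^\kappa,\mathfrak F^\kappa]\ \text{ in }\Omega\times\R^3,\qquad\mathfrak F^\kappa=M+\kappa\sqrt M\,h\ge0\ \text{ on }\gamma_-
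\]
has a non-negative solution with $M^{-1/2}\mathfrak F^\kappa\in L^\infty$ and
\begin{equation}\label{OW bound}
\nm{\frac{\mathfrak F^\kappa-M}{\sqrt M}-\kappa\sqrt M\Big(\rho+u\cdot v+\vartheta\,\frac{\abs{v}^2-3}2\Big)}_{L^2}\le C\kappa^{3/2}.
\end{equation}
Here $(\rho,u,\vartheta)$ solves (\ref{nsf}). Its boundary values are the limits at infinity of the Milne problem with in-flow data $h$. The mass flux in that problem is chosen so that $\rho+\vartheta$ is constant and $\int_{\partial\Omega}u\cdot\vec n=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main 2}]
For fixed $\kappa$, the function $f(t)=\mathfrak F^\kappa$ solves (\ref{boltzmann}) on $[0,t_\kappa]$ and satisfies (\ref{gaussian}) with $\beta=1/4$. By Theorem \ref{main 1}, the limit as $\e\to0$ equals
\[
\abs{\frac1\kappa\iint\psi\chi\,(\mathfrak F^\kappa-M)\ud x\ud v-\int_\Omega\psi\,(\rho,u,\vartheta)\ud x}^2 .
\]
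The Gaussian moments give
\[
\int_{\R^3}\chi M\Big(\rho+u\cdot v+\vartheta\,\frac{\abs{v}^2-3}2\Big)\ud v=(\rho,u,\vartheta).
\]
Since $\psi\chi\sqrt M\in L^2(\Omega\times\R^3)$, the bound (\ref{OW bound}) shows that the limit is at most $C\kappa$. It tends to zero as $\kappa\to0$.
\end{proof}

\end{document}
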